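\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\hh}{\hat h}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\slo}{\operatorname{sl}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Determination of an elliptic curve by its heights]
{On the determination of an elliptic curve by its canonical heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how much of an elliptic curve over $\Q$ is recorded by the
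canonical heights of its rational points. We show that a curve of rank
at least $3$ is determined up to isogeny by the set of these heights,
and that every isometry between rank $3$ sublattices of two
Mordell--Weil lattices comes from an isogeny. For a curve $y^2=x^3+n$
of rank at least $3$ the heights determine $n$ up to a sixth power.
We also treat similar lattices, and abelian varieties over number fields.
\end{abstract}

\maketitle

\section{Introduction}

The canonical height $\hh$ of an elliptic curve $E$ over $\Q$ turns
$E(\Q)/E(\Q)_{\rm tors}$ into a Euclidean lattice, the Mordell--Weil
lattice. Estimates for this lattice are the main tool for finding
generators in families. Following Duquesne (\cite{Du}), Fujita and Nara
(\cite{FN}) studied the curves
\[
E_{a,b}:y^2=x^3+a^6+16b^6
\]
with the points
\[
P_1=(-a^2,4b^3),\quad P_2=(2ab,a^3+4b^3),\quad P_3=(-2ab,a^3-4b^3),
\]
under the conditions
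\begin{equation}\label{eq:FN}
a,b\geq3 \text{ odd and coprime},\quad v_3(b)=1,\quad
a^6+16b^6 \text{ square-free}.
\end{equation}
They proved that the three points are independent, that any two of them
extend to a basis, and that
$\hh(P_i)=\frac13\log(a^6+16b^6)+O(1)$. So the heights show the size of
the curve. It is natural to ask whether they show the curve itself.

Over function fields they do not. All the curves $y^2=x^3+f(t)$ over
$\C(t)$ with $f$ square-free of degree $6$ have the lattice $E_8$
(\cite{Sh}). Over $\Q$, the $L$-function determines the isogeny class by
Faltings' theorem (\cite{Fa}). Recently Shiga (\cite{Shiga1},
\cite{Shiga2}) asked to what extent the quantities in the Birch and
Swinnerton-Dyer conjecture determine the curve, and showed that the real
period determines the isogeny class. We know of no earlier result of this
kind for the Mordell--Weil lattice.

Our main theorem says that even the bare set
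\[
\mathcal H(E)=\{\hh(P): P\in E(\Q)\}\subset\R,
\]
with no multiplicities and no group structure, is enough.

\begin{thm}\label{main}
Let $E$, $E'$ be elliptic curves over $\Q$, and assume that the rank of
$E(\Q)$ is at least $3$. If $\mathcal H(E)=\mathcal H(E')$, then there is
an isogeny $E\to E'$ over $\Q$ whose degree is a square.
\end{thm}

If we know which point corresponds to which, three points suffice.
We write $E(\Q)_\Q$ for $E(\Q)\otimes\Q$.

\begin{thm}\label{torelli}
Let $E$, $E'$ be elliptic curves over $\Q$, $V$ a subspace of
$E(\Q)_\Q$ and $c>0$ a real number. Let $\iota:V\to E'(\Q)_\Q$ be a linear
map with $\hh(\iota P)=c\,\hh(P)$ for all $P\in V$. Then $\iota$ is the
restriction of a rational multiple of an isogeny $E\to E'$ over $\Q$,
provided that
\begin{itemize}
\item[(1)] $c$ is rational and $\dim V\geq3$, or
\item[(2)] $\dim V\geq 11$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
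\begin{itemize}
\item[(1)] Let $E$, $E'$ be the curves $y^2=x^3+n$, $y^2=x^3+n'$ with
$n,n'$ non-zero integers. If $E(\Q)$ has rank at least $3$ and
$\mathcal H(E)=\mathcal H(E')$, then $n/n'$ is a sixth power in $\Q$.
\item[(2)] If $E$ is any elliptic curve over $\Q$ of rank at least $3$,
then the only linear isometries of $E(\Q)_\Q$ are $\pm1$.
\item[(3)] A pair $(a,b)$ satisfying $(\ref{eq:FN})$ is determined by the
Gram matrix of $P_1,P_2,P_3$.
\end{itemize}
\end{cor}

The same phenomenon occurs in every dimension and over every number field.

\begin{thm}\label{abelian}
For $i=1,2$ let $A_i$ be a non-zero abelian variety over a number field
$K_i$, and $\hh_i$ the canonical height of an ample symmetric line bundle
on $A_i$. Put $A_i'=\Res_{K_i/\Q}A_i$ and $g=\dim A_1'+\dim A_2'$.
Let $V$ be a subspace of $A_1(K_1)\otimes\Q$ and
$\iota:V\to A_2(K_2)\otimes\Q$ a linear map with
$\hh_2(\iota P)=c\,\hh_1(P)$ for all $P\in V$, where $c>0$.
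\begin{itemize}
\item[(1)] If $c$ is rational and $\dim V>g$, then
$\Hom_\Q(A_1',A_2')\neq0$.
\item[(2)] If $A_1'$, $A_2'$ are simple over $\Q$ and $\dim V>5g$, then
they are isogenous over $\Q$.
\end{itemize}
\end{thm}

\begin{rem}
All these statements are unconditional, and none of them requires the
exact rank to be known. We obtain nothing for elliptic curves of rank
at most $2$. In rank $2$ our key inequality becomes an equality, just as
the proof of the six exponentials theorem stops short of the four
exponentials conjecture.
\end{rem}

The graph of an isometry is totally isotropic for the difference of the
two heights on $E\times E'$. So we have to show that subspaces
$X\subset A(\Q)_\Q$ and $Y\subset\hat A(\Q)_\Q$, for an abelian variety $A$
and its dual $\hat A$, cannot be large and orthogonal without a geometric
reason. This is Theorem \ref{orth}. For a simple $A$ it reads
\[
\dim X\cdot\dim Y\leq(\dim A)^2 .
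\]
First we lift $X$ to the extension $G$ of $A$ by a torus defined by $Y$.
By orthogonality the lifts lie on a compact subgroup of $G(\R)$ of small
dimension. Next we use Fourier expansion on this subgroup and the product
formula to show that certain determinants vanish. A zero estimate then
gives an abelian subvariety of $A$. For Theorem \ref{main} no linear map is
given in advance. We produce one from the Zariski closure of the pairs of
points of equal height, by applying Theorem \ref{orth} to its tangent
spaces and counting its integral points.

The description of the height pairing by the extension $G$ is due to
Bloch (\cite{Bl}). The closest earlier work is that of Bertrand
(\cite{Be1}, \cite{Be2}, \cite{Be3}), who related orthogonality in
Mordell--Weil groups to rational points on compact subgroups of $G$ and
brought transcendence theory to the question. Our argument is modelled on
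the six exponentials theorem in several variables of Waldschmidt and
Masser (\cite{Wa1}, \cite{Ma}). It uses Laurent's interpolation
determinants (\cite{La}), and slopes in the manner of Roy (\cite{Ro}).
Waldschmidt's algebraic subgroup theorem (\cite{Wa2}) also applies to $G$,
but it assigns quadratic growth to every coordinate of a non-split
extension, which is too weak for rank $3$. We use the linear growth in the
toric direction, and therefore give the whole proof.

The sections are arranged as follows. Section \ref{sec:pre} fixes
notation on heights and slopes. In Section \ref{sec:lift} we lift the
points to $G$, and in Section \ref{sec:det} we estimate the determinant.
In Section \ref{sec:orth} we deduce the bound for orthogonal subspaces.
In Section \ref{sec:proofs} we prove the results stated above.
The zero estimate used in Section \ref{sec:orth} is proved last, in
Section \ref{sec:zero}.

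\section{Preliminaries}\label{sec:pre}

Abelian varieties, their abelian subvarieties and their homomorphisms are
defined over $\Q$ unless we say otherwise. In particular $\End(E)=\Z$ for
an elliptic curve $E$. For an abelian subvariety $B\subset A$ we have
$(A/B)(\Q)_\Q=A(\Q)_\Q/B(\Q)_\Q$ by Poincar\'e's reducibility theorem. If
$X$ is a subspace of $A(\Q)_\Q$, we write $X\cap B$ for
$X\cap B(\Q)_\Q$. We denote by $B^\perp$ the identity component of the
kernel of $\hat A\to\hat B$. Its dimension is $\dim A/B$.

We use local heights in the form of metrics. A line bundle is
\emph{rigidified} if its fibre at $0$ is trivialized.

\begin{thm}[N\'eron, Tate; see {\cite[Section 9.5]{BG}}]\label{neron}
For each place $v$ of $\Q$, each rigidified line bundle $L$ on an abelian
variety $A$ has a canonical continuous and bounded metric $\|\cdot\|_v$
over $A(\overline{\Q}_v)$, with the following properties.
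\begin{itemize}
\item[(1)] The metrics are compatible with rigidified isomorphisms, tensor
products and pull-backs by homomorphisms.
\item[(2)] For almost all primes the metric is given by a fixed integral
model. For $v=\infty$ its curvature is translation invariant.
\item[(3)] If $P\in A(\Q)$ and $\xi$ is a non-zero element of the fibre
$L_P$, then $\hh_L(P)=-\sum_v\log\|\xi\|_v$.
\end{itemize}
\end{thm}

For a section $f$ of $L$ we write $|f|_v$ for the supremum of $\|f\|_v$ on
$A(\overline{\Q}_v)$. If $f\neq0$, then $|f|_p=1$ for almost all $p$.

We regard a point $Q\in\hat A(\Q)$ as a rigidified line bundle, and put
$\langle P,Q\rangle=\hh_Q(P)$. This pairing is bilinear, it is unchanged
when the roles of $A$ and $\hat A$ are exchanged, and a homomorphism is
adjoint to its dual. For $R\in A(\Q)$ let $t_R$ be the translation by $R$,
and put
\begin{equation}\label{eq:phi}
\varphi_L(R)=t_R^*L\otimes L^{-1}\otimes L_R^{-1}.
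\end{equation}
The metric which $L$ induces on $(\ref{eq:phi})$ is the canonical one.
Indeed both metrics are compatible with the addition of $A$, by the theorem
of the cube and Theorem \ref{neron} (1). So the logarithm of their ratio
is a bounded homomorphism to $\R$, which must vanish.
The homomorphism $\varphi_L:A\to\hat A$ is an isogeny if $L$ is ample, and
\[
\langle P,\varphi_L(R)\rangle=\hh_L(P+R)-\hh_L(P)-\hh_L(R).
\]

We identify an elliptic curve with its dual by the principal polarization,
and normalize $\hh(P)=\langle P,P\rangle$ as in \cite{FN}. On a product
the pairing is the sum of the pairings of the factors. A one-dimensional
abelian subvariety of $E\times E'$, other than the two factors, is the
graph of a non-zero $\psi\in\Hom(E,E')\otimes\Q$. If $\psi=t\phi$ with
$t\in\Q$ and $\phi$ an isogeny, then
\begin{equation}\label{eq:deg}
\hh(\psi P)=t^2(\deg\phi)\,\hh(P).
\end{equation}

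Next we define slopes. For $A\neq0$ and a subspace $X\subset A(\Q)_\Q$
we put
\[
\slo(X)=\frac{\dim X}{\dim A},\qquad
\mu(X)=\min_{B\subsetneq A}\frac{\dim (X/(X\cap B))}{\dim (A/B)} .
\]
Then $\mu(X)\leq\slo(X)$, and both numbers are invariant under isogenies.

\begin{lem}\label{slope}
\begin{itemize}
\item[(1)] The number $\mu(X)$ does not decrease when $A$ is replaced by a
non-zero quotient and $X$ by its image.
\item[(2)] There is a non-zero abelian subvariety $B_0\subset A$ such that
$X_0=X\cap B_0$, as a subspace of $B_0(\Q)_\Q$, satisfies
$\mu(X_0)=\slo(X_0)\geq\slo(X)$, and
$\dim(X_0\cap B)\leq\slo(X_0)\dim B$ for all $B\subset B_0$.
\end{itemize}
\end{lem}

\begin{proof}
A quotient of a quotient of $A$ is a quotient of $A$, which gives (1).
For (2) take $B_0\neq0$ with $\dim(X\cap B_0)/\dim B_0$ maximal.
\end{proof}

\section{Lifting the points}\label{sec:lift}

We fix an abelian variety $A$ of dimension $g\geq1$, and non-zero
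subspaces $X\subset A(\Q)_\Q$, $Y\subset\hat A(\Q)_\Q$ of dimensions $r$,
$s$. Let $\rho$ be the rank of the real matrix of the pairing on
$X\times Y$.

Let $L$ be a very ample rigidified line bundle which is the square of a
symmetric one. We choose a basis of $Y$ of the form
$Q_j=\varphi_L(R_j)$ with $R_j\in A(\Q)$. Let $\pi:G\to A$ be the fibre
product of the complements of the zero sections in
$Q_1^{-1},\dots,Q_s^{-1}$. Its points are
\[
\gamma=(P;u_1,\dots,u_s),\qquad 0\neq u_j\in(Q_j^{-1})_P .
\]
The rigidified isomorphisms
$(Q_j)_P\otimes(Q_j)_{P'}\simeq(Q_j)_{P+P'}$ make $G$ a commutative
algebraic group, an extension of $A$ by $\Gm^s$. They are isometries, so
\[
\ell_v(\gamma)=(\log\|u_1\|_v,\dots,\log\|u_s\|_v)
\]
is a continuous homomorphism $G(\overline{\Q}_v)\to\R^s$. For $w\in\R^s$
we write $e^w\gamma$ for the point with coordinates $e^{w_j}u_j$.
We denote the identity component of $G(\R)$ by $G(\R)^0$.

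\begin{lem}\label{lift}
There are $\gamma_1,\dots,\gamma_r\in G(\Q)\cap G(\R)^0$ such that the
points $\pi(\gamma_i)$ form a basis of $X$, $\ell_p(\gamma_i)=0$ for all
primes $p$, and the vectors $\ell_\infty(\gamma_i)$ span a real vector
space $W$ of dimension $\rho$.
\end{lem}

\begin{proof}
Take a basis of $X$ in $A(\Q)$ and any rational lifts $\gamma_i$. Then
$\ell_p(\gamma_i)=0$ for almost all $p$. The map $\ell_p$ induces a
continuous homomorphism from the profinite group $A(\Q_p)$ to
$(\R/\Z\log p)^s$, and such a homomorphism has finite image. So after
passing to multiples we have $\ell_p(\gamma_i)\in(\Z\log p)^s$ for all $p$,
and $\gamma_i\in G(\R)^0$. Multiplying the coordinates $u_j$ by positive
rational numbers, we make all $\ell_p(\gamma_i)$ zero. Now Theorem
\ref{neron} (3) gives
$\ell_\infty(\gamma_i)=(\langle\pi(\gamma_i),Q_j\rangle)_j$.
\end{proof}

\begin{lem}\label{torus}
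There are a holomorphic homomorphism $\theta:\C^g/\Z^g\to G(\C)$ and a
nowhere vanishing holomorphic section $\varepsilon$ of $(\pi\theta)^*L$
with the following properties.
\begin{itemize}
\item[(1)] Every $\gamma\in G(\R)^0$ equals
$e^{\ell_\infty(\gamma)}\theta(z)$ for some $z\in\R^g$.
\item[(2)] $\ell_\infty(\theta(z))$ is a linear function of $\im z$.
\item[(3)] $\log\|\varepsilon(z)\|_\infty$ is a quadratic form in $\im z$.
\end{itemize}
\end{lem}

\begin{proof}
Let $T$ be the kernel of $\ell_\infty$ on $G(\R)^0$. Then
$G(\R)^0=T\times\R_{>0}^s$. So $T$ is connected of dimension $g$, and it is
compact because $A(\R)$ is. We choose an isomorphism $\R^g/\Z^g\simeq T$
and extend it to $\theta$ by the exponential map of $G(\C)$. This gives
(1). We have (2) because $\ell_\infty\circ\theta$ is a continuous
homomorphism vanishing on $\R^g$.

The map $T\to A(\R)$ has finite kernel. Hence $\pi\theta$ identifies
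$A(\C)$ with $\C^g/\Omega$ for a lattice $\Omega\supset\Z^g$, and complex
conjugation acts by $z\mapsto\bar z$. Let $h$ be the Hermitian form of $L$.
The semicharacter of $L$ is trivial, since $L$ is the square of a symmetric
bundle. By the Appell--Humbert theorem (\cite[Section 2]{Mu}), local
sections of $L$ are functions $\vartheta$ with
\[
\vartheta(z+\omega)=e^{\pi h(z,\omega)+\pi h(\omega,\omega)/2}\vartheta(z)
\qquad(\omega\in\Omega),
\]
and we may take the norm to be $|\vartheta(z)|e^{-\pi h(z,z)/2}$. Since
$L$ is defined over $\R$, conjugation changes the sign of $\im h$. So $h$
is real on $\R^g\times\R^g$, and $h(z,\bar z')$ is a symmetric bilinear
form in $z,z'$. Therefore $\varepsilon(z)=e^{\pi h(z,\bar z)/2}$ satisfies
the above functional equation for $\omega\in\Z^g$. Its norm is
$e^{-\pi h(\im z,\im z)}$.
\end{proof}

For $m\in\Z^s$ we put $Q^m=\bigotimes Q_j^{m_j}$ and
$u^m=\bigotimes u_j^{m_j}$. A section $F$ of $L^k\otimes Q^m$ on $A$
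defines a section of $\pi^*L^k$ on $G$ by $F(\gamma)=F(P)\otimes u^m$.
We say that it has \emph{weight} $m$. Non-zero sections of distinct weights
are linearly independent, and
\begin{equation}\label{eq:norm}
\|F(\gamma)\|_v\leq|F|_v\,e^{m\cdot\ell_v(\gamma)} .
\end{equation}

\section{Estimate of the determinant}\label{sec:det}

We keep the notation of Section \ref{sec:lift}, and fix real numbers
$\delta,\lambda$ with
\begin{equation}\label{eq:param}
\delta\geq0,\qquad 0<\lambda\leq1+\delta,\qquad
s\lambda>g+\rho(2+\delta).
\end{equation}
For a positive integer $N$ we put
\[
D=\lceil N^\delta\rceil,\quad M=\lfloor N^\lambda\rfloor,\quad U=DN^2,
\quad
\Gamma(N)=\Bigl\{\sum_i n_i\gamma_i: 0\leq n_i\leq N\Bigr\}.
\]
Note that $M\leq DN$. In this section and the next, $C$ and $c$ denote
positive constants independent of $N$, which may change from line to line.

\begin{prop}\label{aux}
If $N$ is large, there are sections $F_m$ of $L^{2D}\otimes Q^m$
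$(m\in\{0,\dots,M\}^s)$, not all zero, such that $F=\sum_mF_m$ vanishes on
$\Gamma(N)$.
\end{prop}

\begin{proof}
We first construct small sections. Fix algebraically independent sections
$f_0,\dots,f_g$ of $L$. Let $n\in\{0,\dots,N\}^s$ and $R=\sum n_jR_j$.
By $(\ref{eq:phi})$ we have an isometry
$L\otimes Q^n\simeq t_R^*L\otimes L_R^{-1}$. Choose a rational
$\xi\in L_R$ with $1\leq\|\xi\|_\infty\leq2$, and put
$\tau_n=t_R^*f_0\otimes\xi^{-1}$. Then $|\tau_n|_v=|f_0|_v/\|\xi\|_v$, so
\[
|\tau_n|_\infty\leq C,\qquad
\sum_p\log|\tau_n|_p\leq C+\hh_L(R)\leq CN^2 .
\]
Since $M\leq DN$, we can fix for each $m\in\{0,\dots,M\}^s$ a decomposition
$m=n^{(1)}+\dots+n^{(D)}$ with $n^{(i)}\in\{0,\dots,N\}^s$. We multiply
$\tau_{n^{(1)}}\cdots\tau_{n^{(D)}}$ by all monomials of degree $D$ in
$f_0,\dots,f_g$. As $m$ varies we obtain linearly independent sections
$S_1,\dots,S_J$ of $\pi^*L^{2D}$, each of a single weight, where
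\begin{equation}\label{eq:J}
J=\binom{D+g}{g}(M+1)^s\geq cN^{g\delta+s\lambda}.
\end{equation}
They satisfy
\begin{equation}\label{eq:size}
|S_\alpha|_\infty\leq C^D,\qquad \sum_p\log|S_\alpha|_p\leq CU .
\end{equation}

Assume that no non-trivial linear combination of the $S_\alpha$ vanishes on
$\Gamma(N)$. Then there are $\eta_1,\dots,\eta_J\in\Gamma(N)$ such that
\[
\Delta=\det(S_\alpha(\eta_\beta))\in
\bigotimes_{\beta=1}^J (L^{2D})_{\pi(\eta_\beta)}
\]
is not zero. The next two lemmas contradict each other for large $N$.
\end{proof}

\subsection{Non-archimedean part}

\begin{lem}
If $\Delta\neq0$, then $\log\|\Delta\|_\infty\geq-CJU$.
\end{lem}

\begin{proof}
By Theorem \ref{neron} (3),
\[
\sum_v\log\|\Delta\|_v=-2D\sum_\beta\hh_L(\pi(\eta_\beta))\geq-CJU .
\]
Since $\ell_p(\eta_\beta)=0$, the ultrametric inequality and
$(\ref{eq:norm})$ give $\|\Delta\|_p\leq\prod_\alpha|S_\alpha|_p$.
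So $\sum_p\log\|\Delta\|_p\leq CJU$ by $(\ref{eq:size})$.
\end{proof}

\subsection{Archimedean part}

\begin{lem}
There is $\kappa>0$ such that
$\log\|\Delta\|_\infty\leq-cJUN^\kappa$ for large $N$.
\end{lem}

\begin{proof}
Let $S$ be one of the $S_\alpha$, of weight $m$. For $z\in\C^g$ and
$w\in\R^s$ we can write
\[
S(e^w\theta(z))=\Phi(z)\,e^{m\cdot w}\,\varepsilon(z)^{2D},
\]
where $\Phi$ is entire and $\Z^g$-periodic. By Lemma \ref{torus} (2), (3),
$(\ref{eq:norm})$ and $(\ref{eq:size})$, there is a constant $C_0>0$ with
\[
\log|\Phi(z)|\leq C(D+M|\im z|+D|\im z|^2)\leq C_0(U+D|\im z|^2).
\]
We compute the coefficient of $e^{2\pi ik\cdot z}$ $(k\in\Z^g)$ in $\Phi$
by integrating over $\im z=-\pi k/(C_0D)$. Its absolute value is at most
\[
\exp\bigl(C_0U-\pi^2|k|^2/(C_0D)\bigr).
\]

Choose a basis $w_1,\dots,w_\rho$ of $W$, independent of $N$, such that
every $\gamma\in\Gamma(N)$ has $\ell_\infty(\gamma)=N\sum t_iw_i$ with
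$|t_i|\leq1$. Put $w=N\sum t_iw_i$. Since $MN\leq U$, Cauchy's inequality
on the polydisc of radius $e$ bounds the coefficient of $t^j$ in
$e^{m\cdot w}$ by $\exp(CU-|j|)$, where $|j|=j_1+\dots+j_\rho$. Putting
$\nu(k,j)=|k|^2/D+|j|$, we have
\begin{equation}\label{eq:series}
\Phi(z)e^{m\cdot w}=\sum_{k,j}a_{k,j}\,e^{2\pi ik\cdot z}\,t^j,
\qquad |a_{k,j}|\leq\exp\bigl(CU-c\,\nu(k,j)\bigr).
\end{equation}
If $\rho=0$, the variables $t$ are absent.

By Lemma \ref{torus} (1), each $\eta_\beta$ corresponds to a real $z$ and
to a $t$ with all $|t_i|\leq1$. There $\|\varepsilon(z)\|_\infty=1$ and
$|e^{2\pi ik\cdot z}t^j|\leq1$. So $\|\Delta\|_\infty=|\det\mathcal M|$,
where $\mathcal M$ is the matrix of the values of the $J$ series
$(\ref{eq:series})$ at the $J$ points. Write
$\mathcal M=\mathcal M_0+\mathcal M_1$, where $\mathcal M_0$ collects the
terms with $\nu(k,j)\leq UN^\kappa$. Each pair $(k,j)$ contributes a matrix
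of rank at most $1$. Hence
\[
\operatorname{rank}\mathcal M_0\leq C(DUN^\kappa)^{g/2}(UN^\kappa)^\rho
\leq CN^{g\delta+g+\rho(2+\delta)+(g/2+\rho)\kappa}.
\]
By $(\ref{eq:param})$ and $(\ref{eq:J})$ this is at most $J/2$, if $\kappa$
is small and $N$ is large.

We have $\sum_{k,j}e^{-c\nu(k,j)/2}\leq CD^{g/2}$ and $\log J\leq CU$.
So the operator norms of $\mathcal M$ and $\mathcal M_1$ are at most
$\exp(CU)$ and $\exp(CU-cUN^\kappa)$ respectively. The first number bounds
all singular values of $\mathcal M$. The second bounds at least $J/2$ of
them, because $\mathcal M=\mathcal M_1$ on the kernel of $\mathcal M_0$.
The product of the singular values is $|\det\mathcal M|$, and the lemma
follows.
\end{proof}

\section{Bound for orthogonal subspaces}\label{sec:orth}

For an abelian subvariety $B\subset A$ we put
\[
g_B=\dim(A/B),\qquad r_B=\dim(X/(X\cap B)),\qquad s_B=\dim(Y\cap B^\perp).
\]
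These numbers also make sense for an abelian subvariety $B$ of $A_\C$.
Namely $r_B$ is the rank of the image of $\sum\Z\pi(\gamma_i)$ in $A_\C/B$,
and $s_B$ is the rank of the group of $m\in\Z^s$ such that $Q^m$ is trivial
on $B$.

\begin{prop}\label{key}
Let $A,X,Y,\rho$ be as in Section \ref{sec:lift}, and let $\delta,\lambda$
satisfy $(\ref{eq:param})$. Then there is an abelian subvariety
$B\subsetneq A$ over $\Q$ such that
\[
r_B\leq\delta g_B+\lambda s_B .
\]
\end{prop}

We need the following lemma, whose proof is postponed to Section
\ref{sec:zero}.

\begin{lem}\label{zero}
If $F$ is as in Proposition \ref{aux}, then there is an abelian subvariety
$B\subsetneq A_\C$ with $N^{r_B}\leq CD^{g_B}M^{s_B}$. The constant $C$
depends only on $A$, $L$, $r$ and $s$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{key}]
The triple $(g_B,r_B,s_B)$ takes only finitely many values. So Proposition
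\ref{aux} and Lemma \ref{zero}, for one sufficiently large $N$, give
$B\subsetneq A_\C$ satisfying the inequality. Let $B'$ be the identity
component of the Zariski closure of $B\cap\sum\Z\pi(\gamma_i)$. It is
defined over $\Q$, and $r_{B'}=r_B$, $g_{B'}\geq g_B$, $s_{B'}\geq s_B$.
So $B'$ satisfies the inequality too.
\end{proof}

\begin{thm}\label{orth}
Let $A$ be a non-zero abelian variety over $\Q$. If the subspaces
$X\subset A(\Q)_\Q$ and $Y\subset\hat A(\Q)_\Q$ are orthogonal, then
\[
\slo(X)\,\mu(Y)\leq1 .
\]
\end{thm}

\begin{proof}
We first show that any orthogonal pair with $Y\neq0$ satisfies
\begin{equation}\label{eq:weak}
\mu(X)\leq\max\{1,1/\slo(Y)\}.
\end{equation}
We may assume that $\mu(X)>0$. Lemma \ref{slope} (2), applied to $Y$, gives
a subvariety $B_0\subset\hat A$. We replace $\hat A$ by $B_0$, $Y$ by
$Y\cap B_0$, $A$ by its quotient $\hat B_0$ and $X$ by its image. The pair
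remains orthogonal, and neither $\mu(X)$ nor $\slo(Y)$ decreases. Now
$s_B\leq\slo(Y)g_B$ for all $B$. Since $\rho=0$, any $\lambda>1/\slo(Y)$
and $\delta=\max\{0,\lambda-1\}$ satisfy $(\ref{eq:param})$. By Proposition
\ref{key},
\[
\mu(X)\leq r_B/g_B\leq\max\{0,\lambda-1\}+\lambda\slo(Y).
\]
Letting $\lambda$ tend to $1/\slo(Y)$, we obtain $(\ref{eq:weak})$.

Now assume that $\slo(X)\mu(Y)>1$. We make the same replacement with the
roles of $X$ and $Y$ exchanged, so that $\mu(X)=\slo(X)$. Then
\[
\mu(X)>1/\mu(Y)\geq1/\slo(Y),\qquad \mu(Y)>1/\slo(X).
\]
So $(\ref{eq:weak})$ gives $\mu(X)\leq1$, and $(\ref{eq:weak})$ for $\hat A$
gives $\mu(Y)\leq1$. This contradicts $\mu(X)\mu(Y)>1$.
\end{proof}

\section{Determination of the curve}\label{sec:proofs}

We begin with the results in which a linear map is given. Here $c$ is again
the ratio of the heights.

\begin{proof}[Proof of Theorem \ref{abelian}]
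The norm of an ample symmetric bundle on $A_i$ is an ample symmetric bundle
on $A_i'$. Its canonical height on $A_i'(\Q)=A_i(K_i)$ is a positive
rational multiple of $\hh_i$. So we may assume that $K_1=K_2=\Q$. Let
$L_1,L_2$ be the two bundles, $A=A_1\times A_2$, and $X$ the graph of
$\iota$. Note that $\iota$ is injective.

(1) We have $\slo(X)>1$. Take $B_0$ and $X_0$ as in Lemma \ref{slope} (2).
Assume that $\Hom(A_1,A_2)=0$. Then $A_1$ and $A_2$ have no common simple
factor, so $B_0=B_1\times B_2$ with $B_i\subset A_i$. Put
\[
Y_0=\{(c\,\varphi_{L_1|B_1}(P),\,-\varphi_{L_2|B_2}(\iota P)):
(P,\iota P)\in X_0\}\subset\hat B_0(\Q)_\Q .
\]
It is orthogonal to $X_0$ by the assumption on $\iota$. It is the image of
$X_0$ under an isogeny, because $c$ is rational. Therefore
$\slo(X_0)\mu(Y_0)=\slo(X_0)^2>1$, contrary to Theorem \ref{orth}.

(2) Take a subspace $V_0\subset V$ of dimension $g$, and put
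$Y=\varphi_{L_1}(V_0)\times\varphi_{L_2}(\iota V_0)$. Then $s=2g$. In
corresponding bases, the last $g$ columns of the matrix of the pairing on
$X\times Y$ are $c$ times the first $g$. So $\rho\leq g$, and
$\delta=1+\epsilon$, $\lambda=2+\epsilon$ satisfy $(\ref{eq:param})$ for
every $\epsilon>0$. For small $\epsilon$, Proposition \ref{key} gives
$B\subsetneq A$ with
\[
r_B\leq5g+3g\epsilon<\dim X .
\]
Hence $B(\Q)_\Q$ contains a point $(P,\iota P)$ with $P\neq0$. If $A_1$,
$A_2$ were not isogenous, then $B$ would be $0$ or one of the two factors,
which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
(1) On $E\times E'$ the subspaces
\[
X=\{(P,\iota P):P\in V\},\qquad Y=\{(cP,-\iota P):P\in V\}
\]
are orthogonal, and $\slo(X)>1$. So $\mu(Y)<1$ by Theorem \ref{orth}.
The minimum defining $\mu(Y)$ is not attained at the zero subvariety, since
$\slo(Y)>1$. Hence there is a one-dimensional $B\subset E\times E'$ with
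$Y\subset B(\Q)_\Q$. It is not a factor, so it is the graph of some
$\psi\in\Hom(E,E')\otimes\Q$. Then $\iota=-c\psi$ on $V$.

(2) The proof of Theorem \ref{abelian} (2), with $g=2$, gives a non-zero
$P\in V$ such that $(P,\iota P)$ lies on a one-dimensional abelian
subvariety. So $c$ is rational by $(\ref{eq:deg})$, and (1) applies.
\end{proof}

For Theorem \ref{main} we need two more consequences of Theorem \ref{orth}.

\begin{lem}\label{span}
If $E(\Q)$ has rank $r\geq2$, then the $\Q$-vector space spanned by
$\mathcal H(E)$ has dimension at least $r^2/4$.
\end{lem}

\begin{proof}
Let $k$ be this dimension. Take a basis $e_1,\dots,e_r$ of $E(\Q)_\Q$ and
an endomorphism $T$ of this vector space with no rational eigenvalue. Let
$Y\subset E^r(\Q)_\Q$ be spanned by $(e_i)_i$ and $(Te_i)_i$. The
coordinates of any non-zero element of $Y$ are linearly independent.
Since $\End(E)=\Z$, such an element lies on no proper abelian subvariety of
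$E^r$. So $\mu(Y)=2/r$. All pairings lie in the span of $\mathcal H(E)$.
Hence the orthogonal space $X$ of $Y$ is defined by $2k$ rational linear
equations, and $\dim X\geq r^2-2k$. By Theorem \ref{orth},
$2(r^2-2k)\leq r^2$.
\end{proof}

Let $E$, $E'$ have ranks $r$, $r'$. We identify their Mordell--Weil
lattices with $\Z^r$, $\Z^{r'}$, and put
\[
\mathcal S=\{(P,P')\in\Z^r\times\Z^{r'}:\hh(P)=\hh(P')\neq0\}.
\]
Let $Z$ be the Zariski closure of $\mathcal S$ in $\C^{r+r'}$. The points
of $\mathcal S$ are dense in every irreducible component of $Z$, so every
component is defined over $\Q$. Fix a basis of the $\Q$-span of
$\mathcal H(E)\cup\mathcal H(E')$. The coordinates of the two heights in
this basis are tuples $q$, $q'$ of quadratic forms with rational
coefficients, and $q=q'$ on $Z$.

\begin{prop}\label{dim4}
Assume that there is no isogeny $E\to E'$ of square degree. Then
$\dim Z\leq4$.
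\end{prop}

\begin{proof}
Let $Z_0$ be a component, and $(P,P')\in\mathcal S$ a smooth point of
$Z_0$. Let $X$ be the space of rational tangent vectors of $Z_0$ at this
point. Then $\dim X=\dim Z_0$. Differentiating $q=q'$, we obtain
\begin{equation}\label{eq:tangent}
\langle R,P\rangle=\langle R',P'\rangle\qquad\text{for all }(R,R')\in X .
\end{equation}
So $X$ is orthogonal to $Y=\Q(P,-P')$. By the assumption and
$(\ref{eq:deg})$, the point $(P,-P')$ lies on no proper abelian subvariety
of $E\times E'$. Hence $\mu(Y)=1/2$, and $\dim X\leq4$ by Theorem
\ref{orth}.
\end{proof}

In particular, if $r\geq5$ and the curves are not isogenous, then a point
of $\Z^r$ outside a proper algebraic subset has a height which does not
occur on $E'$ at all. To reach the ranks $3$ and $4$ we count points.

\begin{thm}[Pila, \cite{Pi}]\label{pila}
An irreducible affine variety of dimension $n\geq1$ and degree $d$ has
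$O(N^{n-1+1/d+\epsilon})$ integral points with coordinates bounded by $N$,
for every $\epsilon>0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
By symmetry we may assume that $r\geq r'$, and still $r\geq3$. Assume that
there is no isogeny of square degree. For every non-zero $P\in\Z^r$ choose
$P'$ with $(P,P')\in\mathcal S$. Both heights are positive definite, so
$|P'|=O(|P|)$. There is a component $Z_0$ of $Z$ which, for infinitely many
$N$, contains $(P,P')$ for a fixed positive proportion of the points $P$
with $|P|\leq N$. A proper subvariety of $\C^r$ contains only $O(N^{r-1})$
such $P$. So $Z_0\to\C^r$ is dominant, and
\[
r\leq\dim Z_0\leq4
\]
by Proposition \ref{dim4}.

First assume that $\dim Z_0=r$. By Theorem \ref{pila} the degree of $Z_0$
is $1$. So $Z_0$ is a translate of a linear space defined over $\Q$.
Comparing the terms of degree $2$ in $q=q'$, we see that $\hh(R)=\hh(R')$
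for all rational vectors $(R,R')$ of this linear space. In particular $R=0$
implies $R'=0$. So these vectors form the graph of an isometric linear map
$E(\Q)_\Q\to E'(\Q)_\Q$. By Theorem \ref{torelli} (1) and $(\ref{eq:deg})$
there is an isogeny of square degree, contrary to the assumption.

The remaining case is $r=3$ and $\dim Z_0=4$. Since $r'\leq3$, the tangent
space of $Z_0$ at a smooth point $(P,P')\in\mathcal S$ contains a non-zero
rational vector $(R,0)$. By $(\ref{eq:tangent})$ we have
$\langle R,P\rangle=0$, so $R$ is in the kernel of the differential of $q$
at $P$. These points $P$ are Zariski dense in $\C^3$. Hence the
differential of $q$ has rank at most $2$ everywhere.

Since $\mathcal H(E)=\mathcal H(E')$, the forms $q_1,\dots,q_k$ in the
tuple $q$ are linearly independent, and $k\geq3$ by Lemma \ref{span}. They
define a rational map $\mathbb P^2\dashrightarrow\mathbb P^{k-1}$. The
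closure of its image has dimension at most $1$ and lies in no hyperplane,
so it is a curve of degree at least $2$. A general hyperplane contains at
least two points of the image, and the fibre over each of them is a curve.
Therefore a general linear combination of $q_1,\dots,q_k$ is reducible, and
so every combination is degenerate. But $\hh$ is a real linear combination
of these forms, and it is positive definite. This contradiction proves the
theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) By Theorem \ref{main} there is an isogeny of square degree. So a
generator $\phi$ of the cyclic group $\Hom(E,E')$ has square degree. Over
$\overline\Q$ we can write $\phi=u\circ\alpha$, where $u:E\to E'$ is an
isomorphism and $\alpha\in\Z[e^{2\pi i/3}]$. No integer $l>1$ divides
$\alpha$, since $\phi/l$ would be defined over $\Q$. Applying complex
conjugation to $\phi$, we see that $\bar\alpha/\alpha$ is a unit. Hence
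$\alpha$ has norm $1$ or $3$. The norm is a square, so $\phi$ is an
isomorphism over $\Q$, and $n/n'$ is a sixth power.

(2) This is Theorem \ref{torelli} (1) with $E'=E$ and $c=1$.

(3) Assume that $(a,b)$ and $(a',b')$ give the same Gram matrix. The points
$P_1,P_2,P_3$ are independent and the curves have no rational torsion
(\cite{FN}). We apply Theorem \ref{torelli} (1) to $P_i\mapsto P_i'$. As in
(1), the ratio of the square-free numbers $a^6+16b^6$ and $a'^6+16b'^6$ is
a sixth power, so they are equal. The map is then $\pm1$, and
$P_1'=\pm P_1$ gives $a=a'$, $b=b'$.
\end{proof}

\section{Zero estimate}\label{sec:zero}

It remains to prove Lemma \ref{zero}. The argument is the standard one of
Masser--W\"ustholz and Philippon (\cite{MW}, \cite{Ph}). We need the degree
along the torus to be allowed to exceed the degree along $A$, as in
Nakamaye's version (\cite{Na}). We work over $\C$.

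\begin{proof}[Proof of Lemma \ref{zero}]
Put $d=g+s=\dim G$ and $\Sigma=\Gamma(\lfloor N/d\rfloor)$. For
$0\leq i\leq d$ let
\[
Z_i=\{\gamma\in G: F(\gamma+\sigma_1+\dots+\sigma_i)=0
\text{ for all }\sigma_1,\dots,\sigma_i\in\Sigma\}.
\]
Then $G\neq Z_0\supset Z_1\supset\dots\supset Z_d\ni0$. So
$\dim Z_i=\dim Z_{i+1}$ for some $i<d$. Let $V$ be a component of $Z_{i+1}$
of this dimension, and $H$ the identity component of its stabilizer. Then
$H\neq G$. The set
\[
\mathcal T=\{\gamma\in G: V+\gamma\subset Z_i\}
\]
contains $\Sigma$, and it is the set of common zeros of a family of
translates of $F$. For $\gamma\in\mathcal T$, the variety $V+\gamma$ is one
of the finitely many components of $Z_i$. So $\mathcal T$ is a finite union
of cosets of $H$. We bound their number.

Let $\overline G\to A$ be the $(\mathbb P^1)^s$-bundle obtained by adding
$u_j=0$ and $u_j=\infty$. Let $I_j$ be the divisor $u_j=\infty$, and
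$I=\sum I_j$. The translations of $G$ extend to $\overline G$ and preserve
$I$. Since $Q_j\in\Pic^0(A)$, the divisor $I_j$ is algebraically equivalent
to the divisor $u_j=0$, which it does not meet. So $I_j$ is nef and $I_j^2$
is numerically trivial. Also $I$ is ample on the fibres over $A$. The line
bundle
\[
\mathcal L=\pi^*L^{2D+1}\otimes\mathcal O(MI)
\]
is therefore nef, and $\deg_{\mathcal L}\overline G\leq CD^gM^s$.

Each translate of $F$ is a section of
$\pi^*(L^{2D}\otimes\alpha)\otimes\mathcal O(MI)$ for some
$\alpha\in\Pic^0(A_\C)$. We multiply it by all sections of
$L\otimes\alpha^{-1}$. This bundle is a translate of $L$, so it has no base
points. Thus $\mathcal T$ is the intersection of $G$ with the base locus of
a linear system in $|\mathcal L|$.

The degrees of the components of this base locus have sum at most
$\deg_{\mathcal L}\overline G$. To see this, start with the list consisting
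of $\overline G$. While some member of the list is not in the base locus,
replace it by the components of its intersection with a divisor of the
system which does not contain it. Since $\mathcal L$ is nef, the sum of the
degrees never increases. The final list includes every component of the
base locus.

Put $B=\pi(H)$, $b=\dim B$ and $t=\dim(H\cap\Gm^s)$. The closures of all
cosets of $H$ have the same degree, because $G$ is connected. Since
$\pi^*L$ and $I$ are nef,
\[
\deg_{\mathcal L}\overline H\geq
D^bM^t\,\bigl((\pi^*L)^b\cdot I^t\cdot\overline H\bigr)\geq D^bM^t .
\]
Here the intersection number is the product of $\deg_LB$ and the
$I$-degree of a general fibre of $\overline H\to B$, so it is a positive
integer. Hence $\mathcal T$ consists of at most $CD^{g_B}M^{s-t}$ cosets.
The image of $\Sigma$ in $A_\C/B$ has at least $(N/d)^{r_B}$ elements.
Therefore
\[
N^{r_B}\leq CD^{g_B}M^{s-t}.
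\]

Finally, the characters $m\in\Z^s$ which are trivial on $H\cap\Gm^s$ form a
group of rank $s-t$. For such an $m$, the restriction of $u^m$ to $H$ is
constant on the fibres of $H\to B$. So it descends to a nowhere vanishing
section of $Q^{-m}$ on $B$. This shows that $s-t\leq s_B$. If $B$ were
equal to $A_\C$, then $s_B=0$ by the independence of $Q_1,\dots,Q_s$, and
we would have $H=G$. So $B\neq A_\C$, and the lemma is proved.
\end{proof}

\end{document}
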